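\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\CC}{\mathbb{C}} \newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}} \newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Ade}{\mathbb{A}}
\newcommand{\cA}{\mathcal{A}} \newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}} \newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}} \newcommand{\cC}{\mathcal{C}}
\newcommand{\fg}{\mathfrak{g}} \newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}} \newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}} \newcommand{\fp}{\mathfrak{p}}
\newcommand{\fs}{\mathfrak{s}} \newcommand{\fz}{\mathfrak{z}}
\newcommand{\bs}{\backslash}
\DeclareMathOperator{\GL}{GL} \DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp} \DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ad}{ad} \DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr} \DeclareMathOperator{\conv}{conv}

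\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}

\title{Cones of special subvarieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On every Shimura variety of abelian type, for instance on the moduli space of
principally polarized abelian varieties, the cohomology classes of the special
subvarieties of any given dimension generate a rational polyhedral cone.
This extends the theorem of Bruinier and M\"oller on Heegner divisors.
The proof combines equidistribution with sign changes of Hecke eigenvalues.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

The $d$-dimensional subvarieties of an algebraic variety span a convex cone in
its cohomology. Such cones need not be finitely generated, and few of them are
understood once the dimension and the codimension both exceed one. A Shimura
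variety carries a distinguished countable family of subvarieties, the special
ones, and one may ask whether at least their classes span a finitely generated
cone.

Bruinier and M\"oller \cite{BM} proved this for the primitive Heegner divisors
associated with an even lattice of signature $(n,2)$, $n\geq 3$, that splits off
two hyperbolic planes. Their result covers the moduli spaces of polarized K3
surfaces, and explicit generators were given in \cite{BBFW}. For unimodular
lattices Zuffetti \cite{Zu1} showed that the accumulation rays of the special
cycles of codimension two span a polyhedral cone, and he verified that the whole
cone is polyhedral for $n\leq 74$. In \cite{Zu2} he described the accumulation
rays of orthogonal Shimura subvarieties. All these results concern orthogonal
groups, and the finiteness statements among them depend on the fact that the
cycles are the coefficients of a modular form.

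Here we prove finite generation without a generating series. The example to
keep in mind is the moduli space $\cA_g$ of principally polarized abelian
varieties. Its special subvarieties include the loci of non-simple abelian
varieties, Hilbert modular varieties, unitary Shimura varieties and Mumford
curves. In general, let $X=\Gamma\bs\cD$ be a connected Shimura variety of
dimension~$n$, where $\Gamma$ is any arithmetic group. A special subvariety is
the image of a totally geodesic subdomain of~$\cD$. We call the orbit of this
subdomain under the identity component of $\mathrm{Aut}(\cD)$ its {\em type}.
The definitions are recalled in Section~\ref{sec:background}.

\begin{Thm}\label{thm:intro}
Let $X$ be a connected Shimura variety of abelian type and let $0\leq d\leq n$.
The classes of the special subvarieties of dimension~$d$ generate a rational
polyhedral cone in $H^{2n-2d}(X,\RR)$, and the semigroup they generate is finitely
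generated. The same holds for the special subvarieties of any prescribed type.
\end{Thm}

There is no condition on the dimension, on the codimension or on the level, and
$X$ may be compact or not. The theorem applies to all Siegel, unitary,
orthogonal and quaternionic Shimura varieties and to their products. The version
proved in Theorem~\ref{thm:main} includes weakly special subvarieties.
In Section~\ref{sec:cases} we recover the theorem of \cite{BM} and deduce that
the Hecke correspondences generate a polyhedral cone.

We keep the outline of \cite{BM}: the generators accumulate only at certain
points, and these points are interior in a suitable sense. For the first half we
use the theorem of Mozes and Shah \cite{MS} in the manner of Clozel and Ullmo
\cite{CU,Ul}. That equidistribution controls cycle classes was exploited before
in \cite{MT,KM,TT,Zu2}. The second half is the new part. In \cite{BM} it comes
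from the construction of Borcherds products with prescribed divisor in
\cite{Br}. Our substitute is the following statement, which we also need for
locally symmetric spaces that are not Hermitian (Theorem~\ref{thm:average}).

\begin{Thm}\label{thm:introav}
Let $Z$ be a special subvariety of a connected Shimura variety of abelian type.
There are special subvarieties $Z_1,\dots,Z_s$ of the same type and real numbers
$a_i\geq 0$ such that $[Z]+\sum a_i[Z_i]$ is the class of an invariant
differential form.
\end{Thm}

On $\cA_g$ this says that the sum is tautological. The reason behind
Theorem~\ref{thm:introav} is that a non-trivial system of Hecke eigenvalues in
cohomology cannot consist of non-negative numbers. We deduce this from Shin's
weak transfer from classical groups to $\GL_N$ \cite{Shin}. Shin's theorem
assumes the weighted fundamental lemma, whose outstanding cases are proved in the
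recent preprint \cite{HD} of Halleck-Dub\'e; our results depend on that work.
The transfer is the only reason for the restriction to abelian type. The
remaining Shimura varieties, which have a factor of type $E_6$, $E_7$ or one of
certain factors of type~$D$, are left open. We also make no claim about rational
equivalence in codimension greater than one.

\section{Shimura varieties and weakly special subvarieties}
\label{sec:background}

Here we fix notation and express the class of a special subvariety as an
integral over a homogeneous space.

\medskip
\paragraph{\bf Shimura varieties}
For an algebraic group $H$ over $\QQ$ we write $H^+$ for the identity component
of $H(\RR)$ and $\fh$ for its real Lie algebra, and we put
$H(\QQ)^+=H(\QQ)\cap H^+$. Semisimple groups are connected. Such a group is of
{\em non-compact type} if none of its $\QQ$-simple factors has a compact group of
real points.

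Let $(G,\cD)$ be a connected Shimura datum with $G$ adjoint. Thus $G$ is of
non-compact type and $\cD$ is the Hermitian symmetric domain of $G^+$. Let
$\Gamma\subset G(\QQ)^+$ be an arithmetic subgroup and $X=\Gamma\bs\cD$.
A point $x\in\cD$ determines a Cartan involution $\theta_x$ and a decomposition
$\fg=\fk_x\oplus\fp_x$ with $\fp_x=T_x\cD$. It also determines a circle in
$G^+$, whose generator $J_x$ has centralizer $\fk_x$ and induces the complex
structure on~$\fp_x$. Let $\fp_x^\pm\subset\fp_x\otimes\CC$ be the two eigenspaces.

We say that $X$ is of {\em abelian type} if $(G,\cD)$ comes from the adjoint datum
of a Shimura datum of Hodge type. The symplectic representation of that datum
carries Hodge structures with only two Hodge types. Hence the Lie algebra of $G$
has a faithful representation $V$ over $\QQ$ with
\begin{equation}\label{eq:abelian}
\fp_x^+\cdot\fp_x^+\cdot V_\CC=0\qquad\text{for all } x\in\cD .
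\end{equation}
This is the only consequence of the definition that we use.

\medskip
\paragraph{\bf Totally geodesic orbits}
For a semisimple subgroup $H\subset G$ let
\[
\cD(H)=\{x\in\cD:\ \theta_x(\fh)=\fh\}.
\]
For $x\in\cD(H)$ the orbit $H^+x$ is the symmetric space of $H^+$. It is totally
geodesic, with tangent space $\fh\cap\fp_x$ at~$x$. By Mostow's theorem
\cite{Mos} we have $\cD(H)\cap\cD(H')\neq\emptyset$ for any two semisimple
subgroups $H\subset H'$.

\begin{Lemma}\label{le:cartan}
Let $y=\exp(Y)x$ with $Y\in\fp_x$. If $\theta_x$ and $\theta_y$ both preserve a
subalgebra $\fs\subset\fg$, then $Y$ normalizes $\fs$. In particular $\cD(H)$ is
a single orbit of $H^+Z_G(H)^+$.
\end{Lemma}

\begin{proof}
The map $\theta_y\theta_x=\exp(2\ad Y)$ preserves $\fs$. So does $\ad Y$, since it
is diagonalizable over~$\RR$. The normalizer of a semisimple subalgebra is the sum
of the subalgebra and its centralizer.
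\end{proof}

\paragraph{\bf Weakly special subvarieties}
A {\em geodesic pair} $(H,x)$ consists of a semisimple $\QQ$-subgroup
$H\subset G$ of non-compact type and a point $x\in\cD(H)$ such that
$\fh\cap\fp_x$ is a complex subspace of $\fp_x$. The image $Z(H,x)$ of $H^+x$ in
$X$ is a closed irreducible algebraic subvariety. The subvarieties obtained in
this way are the {\em weakly special} ones. They are exactly the totally geodesic
algebraic subvarieties, and such a subvariety is {\em special} if and only if it
contains a special point \cite[Theorem~4.3]{Moo}. The {\em type} of $Z(H,x)$ is
the $G^+$-orbit of the submanifold $H^+x\subset\cD$.

If $\Gamma'\subset\Gamma$ has finite index, push-forward along
$\Gamma'\bs\cD\to X$ sends the class of $Z(H,x)$ to a positive multiple of the
class of $Z(H,x)$. For questions about cones we may therefore {\em assume that
$\Gamma$ is neat}, and we do so unless stated otherwise.

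We identify $H^{2n-r}(X,\RR)$ with the dual of $H^r_c(X,\RR)$. For an $r$-form
$\alpha$ on $X$ and $\xi\in\bigwedge^rT_x\cD$ we define a function on
$\Gamma\bs G^+$ by $\alpha_\xi(g)=\alpha(g\xi)$. It has compact support if
$\alpha$ has, and $\alpha_{\ell\xi}(g)=\alpha_\xi(g\ell)$ for $\ell\in G^+$.
For a semisimple $\QQ$-subgroup $H$ the orbit $\Gamma\bs\Gamma H^+$ is closed and
carries an $H^+$-invariant probability measure $\mu_H$. Let $(H,x)$ be a geodesic
pair with $\dim_\CC H^+x=d$, and let $\xi$ be the positively oriented unit
$2d$-vector of $\fh\cap\fp_x$. The {\em normalized class} of the pair is the
functional
\begin{equation}\label{eq:class}
z(H,x):\ \alpha\longmapsto\int\alpha_\xi\,d\mu_H
\end{equation}
on $H^{2d}_c(X,\RR)$. It is the integral of $\alpha$ over
$(\Gamma\cap H^+)\bs H^+x$ divided by the volume of this manifold. Hence it is a
positive multiple of the rational class $[Z(H,x)]$.

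A weakly special subvariety may move in a family. The next lemma replaces it by
the total space of that family, a non-factor subvariety in the language of
\cite{Ul}.

\begin{Lemma}\label{le:family}
Let $(H,x)$ be a geodesic pair. Let $H_2$ be the product of the non-compact
$\QQ$-simple factors of the derived group of $Z_G(H)^0$, and put $M=HH_2$.
\begin{enumerate}
\item[i)] The element $J_x$ normalizes $\fm$, the group $Z_G(M)^+$ fixes $x$, and
$\cD(H)=\cD(M)=M^+x$. No proper parabolic $\QQ$-subgroup of $G$ contains $M$.
\item[ii)] For each $y\in\cD(H)$ the pair $(H,y)$ is geodesic, with the same type
and the same normalized class as $(H,x)$. For some $y$ the subvariety $Z(H,y)$ is
special.
\item[iii)] We have $z(H,x)(\alpha)=\int\alpha_\xi\,d\mu_M$ for every closed form
$\alpha$ with compact support.
\end{enumerate}
\end{Lemma}

\begin{proof}
i) Let $\fz$ be the centralizer of $\fh$. It is reductive and $\theta_x$-stable.
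The involution $\theta_x$ preserves each simple ideal of $\fz$ and is trivial on
the compact ones. In particular $x\in\cD(M)$. The operator $\ad J_x$ kills
$\fh\cap\fk_x$ and preserves $\fh\cap\fp_x$. Therefore $J_x\in\fh\oplus\fz$, and
$J_x$ normalizes the ideal $\fm$ of $\fh\oplus\fz$. The center of $\fz$ commutes
with $J_x$, so it lies in $\fk_x$. The centralizer of $\fm$ is the sum of this
center and of compact ideals of $\fz$, so it lies in $\fk_x$ as well.
Lemma~\ref{le:cartan} now gives $\cD(H)=\cD(M)=M^+x$. A semisimple subgroup of a
proper parabolic subgroup lies in a Levi factor and thus commutes with a
non-trivial split torus. This is impossible for~$M$.

ii) Write $y=mx$ with $m\in M^+$. Then $H^+y=mH^+x$, so the pair is geodesic and
of the same type. To compare the classes we may take $m\in H_2^+$. Choose a path
$m_t$ from $1$ to $m$ in $H_2^+$. The maps
\[
(\Gamma\cap H^+)\bs H^+x\longrightarrow X,\qquad hx\longmapsto m_thx=hm_tx,
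\]
are isometric holomorphic immersions at bounded distance from each other. They
form a proper homotopy, so $z(H,y)=z(H,x)$. The circle generated by $J_x$ lies in
the reductive $\QQ$-group $H'=HZ_G(H)^0$. Every maximal torus of $H'_\RR$ is
conjugate under $H'^+$ to one defined over $\QQ$. Hence $H'^+x=\cD(H)$ contains a
special point.

iii) By ii) we have $z(H,x)(\alpha)=\int\alpha_\xi(hm)\,d\mu_H(h)$ for every
$m\in H_2^+$. Integrate this over $(\Gamma\cap H_2^+)\bs H_2^+$.
\end{proof}

In particular $z(H,x)$ depends only on $H$, and there are only countably many
normalized classes.

\medskip
\paragraph{\bf Classical groups}
We call a semisimple $\QQ$-group {\em classical} if its adjoint group is a
product of groups $\Res_{F/\QQ}G_1^{\ad}$, where $F$ is a number field and $G_1$
is an inner form of a quasi-split group $\Sp_{2k}$ $(k\geq1)$, $\SO_{2k+1}$
$(k\geq2)$, $\SO_{2k}$ $(k\geq4)$ or $\mathrm{U}_k$ $(k\geq3)$ over~$F$.

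\begin{Lemma}\label{le:classical}
Suppose that $X$ is of abelian type, and let $L\subset G$ be a semisimple
$\QQ$-subgroup. Assume that for each $\QQ$-simple factor of $L$ there are a point
$x\in\cD(L)$ and a complex subspace of $\fp_x$ that lies in $\fl$ and has non-zero
projection to this factor. Then $L$ is classical. In particular $G$ is classical.
\end{Lemma}

\begin{proof}
Fix a factor, isogenous to $\Res_{F/\QQ}L'$ with $L'$ absolutely simple, and the
corresponding point~$x$. Put $J=\ad J_x$. As a module over $\fl\cap\fk_x$, the
space $\fp_L=\fl\cap\fp_x$ is the sum of the spaces $\fp_\fs=\fs\cap\fp_x$, where
$\fs$ runs through the non-compact simple ideals of~$\fl$. These summands are
irreducible and pairwise non-isomorphic, and $J$ commutes with $\fl\cap\fk_x$.
Hence $\fp_L\cap J\fp_L$ is a sum of some of the $\fp_\fs$, and each of those is
$J$-stable. By assumption one of them belongs to our factor. The ideal $\fs$ is
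then Hermitian. It is the Lie algebra of $L'$ at a real place of $F$, and
$\fp_\fs^+\subset\fp_x^+$.

Let $\nu$ be the minuscule coweight that defines the grading
$\fs_\CC=\fp_\fs^-\oplus\fk_{\fs,\CC}\oplus\fp_\fs^+$. Let $W$ be a non-trivial
irreducible $\fs_\CC$-submodule of $V_\CC$, with highest weight~$\lambda$, and let
$W_0$ be the lowest eigenspace of $\nu$ in~$W$. By \eqref{eq:abelian} we have
$W=W_0\oplus\fp_\fs^+W_0$. Thus $\langle\lambda+\lambda^*,\nu\rangle=1$, where
$\lambda^*$ is the highest weight of the dual. This is the condition of Satake and
Deligne, see \cite[1.3.6--1.3.9]{Del}. It has no solution for $E_6$ and $E_7$. For
$D_4$ its solutions are the fundamental weights of two of the three end nodes.

The set of weights $\lambda$ that occur is non-empty, because $V$ is faithful. It
is stable under the action of the absolute Galois group of $F$ on the Dynkin
diagram, because $V\otimes F$ is a representation of the Lie algebra of $L'$
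over~$F$. So $L'$ has type $A$, $B$, $C$ or $D$ and is not a triality form. If the
type is $A_k$ with $k\geq2$, then $\fs$ is a special unitary Lie algebra, and so
$L'$ is an outer form. These are the groups in our list.
\end{proof}

\section{Convex combinations of Hecke operators}
\label{sec:hecke}

The aim of this section is Theorem~\ref{thm:average}, which writes the average
of a cycle over the whole group as a finite convex combination of its Hecke
translates. It will be fed into the following criterion, a version of
\cite[Lemma~3.1]{BM} that allows infinitely many accumulation points.

\begin{Lemma}\label{le:crit}
Let $\cS$ be a countable subset of a finite-dimensional real vector space.
Suppose that every sequence in $\cS$ has a subsequence $(z_i)$ such that
\begin{enumerate}
\item[i)] the $z_i$ converge to a point $c$;
\item[ii)] for each $i$, the point $c$ is a finite convex combination of elements
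of $\cS$ in which $z_i$ has positive weight.
\end{enumerate}
Then $\conv(\cS)$ is the convex hull of a finite subset of $\cS$.
\end{Lemma}

\begin{proof}
Otherwise there is a sequence in $\cS$ that eventually leaves the convex hull of
each finite subset. Pass to a subsequence as in the statement. Let $W$ be the span
of the vectors $z_i-c$, and choose a finite set $I$ of indices whose vectors
span~$W$. Let $\cS_0$ be the finite set of points that occur in the combinations
ii) for $i\in I$. Then $\conv(\cS_0)$ contains $c+t(z_i-c)$ for $i\in I$ and all
real $t$ with $|t|$ small. It therefore contains a neighborhood of $c$ in $c+W$,
and so it contains almost all~$z_i$. This is a contradiction.
\end{proof}

\paragraph{\bf Hecke operators}
In the remainder of this section $L=\prod_j\Res_{F_j/\QQ}L_j$ is an adjoint
$\QQ$-group of non-compact type, with $L_j$ absolutely simple. Its symmetric space
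$\cD_L$ need not be Hermitian. Let $\widetilde L$ be the simply connected cover.
Fix a point $x\in\cD_L$ with stabilizer $K_\infty\subset L^+$, and a neat compact
open subgroup $K=\prod_vK_v$ of $L(\Ade_f)$. Here $v$ runs through the finite
places of all the fields~$F_j$. Put
\[
\Lambda=L(\QQ)^+\cap K,\qquad \Omega=\Lambda\bs L^+,\qquad Y=\Lambda\bs\cD_L .
\]
Then $Y$ is an orientable manifold and a connected component of
$Y_K=L(\QQ)\bs L(\Ade)/K_\infty K$.

Let $\Sigma$ be the set of places $v$ at which the relevant $L_j$ is split and
$K_v$ is hyperspecial. For $v\in\Sigma$ let $L_v^0$ be the group generated by $K_v$
and the image of $\widetilde L_j(F_{j,v})$. It is the union of the double cosets
$K_v\lambda(\varpi_v)K_v$ with $\lambda$ in the coroot lattice. Let $\cP_v$ be the
set of $K_v$-bi-invariant probability measures on $L_v^0$ with compact support, and
let $\cP$ be the convex hull of all finite products of such measures. This is a
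commutative semigroup with unit~$1$ under convolution. It is stable under the
involution $T\mapsto\check T$ induced by inversion.

An element $T\in\cP$ acts on functions on $L(\QQ)\bs L(\Ade)/K$ by
$Tf(g)=\int f(gh)\,dT(h)$. By strong approximation for $\widetilde L$, the open
set $\Omega^\sharp=L(\QQ)\bs L(\QQ)L^+K$ is stable under right multiplication by
the groups $L_v^0$. So $T$ acts on functions on $\Omega=\Omega^\sharp/K$, by a
finite sum
\begin{equation}\label{eq:hecke}
Tf(g)=\sum_k a_k\,f(\gamma_kg),\qquad a_k>0,\quad\sum_k a_k=1,\quad
\gamma_k\in L(\QQ)^+ .
\end{equation}
This action commutes with right translation by $L^+$, it preserves the invariant
probability measure on~$\Omega$, and its adjoint is given by $\check T$. Likewise
$T$ acts on differential forms on $Y$, with $(T\alpha)_\xi=T(\alpha_\xi)$, and on
the finite-dimensional spaces $H^*(Y,\CC)$ and $H_c^*(Y,\CC)$.

We need the following weak form of the equidistribution of Hecke points
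(compare \cite{COU}).

\begin{Lemma}\label{le:mixing}
Choose for each $j$ a place $v_j\in\Sigma$ of $F_j$. There is a product $A$ of
elements of the $\cP_{v_j}$ such that $A^kf$ converges pointwise to
$\int_\Omega f$ as $k\to\infty$, for every continuous function $f$ on $\Omega$ with
compact support.
\end{Lemma}

\begin{proof}
Choose $B_j=\check B_j\in\cP_{v_j}$ whose support contains $K_{v_j}$ and generates
$L^0_{v_j}$. Put $B=\prod B_j$ and $A=B^2$. Then $A$ is a positive semidefinite
contraction of $L^2(\Omega)$, so $A^k$ converges strongly to the orthogonal
projection onto its fixed space. If $Au=u$, then $\|Bu\|=\|u\|$. Now $Bu$ is an
average of translates of $u$ in the Hilbert space $L^2(\Omega^\sharp)$, and $u$ is
one of them. Hence they all equal $u$, and $u$ is invariant under the groups
$L^0_{v_j}$. As a function on $L^+$ it is then left invariant under those elements
of $\widetilde L(\QQ)$ that map into $K_v$ for all $v$ different from the~$v_j$. By
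strong approximation these are dense in $\widetilde L(\RR)$. So $u$ is constant.

Thus $A^kf\to\int_\Omega f$ in $L^2(\Omega)$. Since $A$ commutes with right
translations and does not increase the supremum norm, the functions $A^kf$ are
equicontinuous. The convergence is therefore pointwise.
\end{proof}

\paragraph{\bf Sign changes}
We first translate positivity of Hecke eigenvalues into a property of Satake
parameters. For $\GL_N$ the next lemma is a classical property of Schur
polynomials from the theory of total positivity.

\begin{Lemma}\label{le:positive}
Let $t$ be a semisimple element of a connected complex reductive group such that
$\tr(t\,|\,U)\in\RR_{\geq0}$ for every algebraic representation~$U$. Then all
eigenvalues of $t$ in every such $U$ are positive real numbers.
\end{Lemma}

\begin{proof}
Let $\sigma$ be the cyclic permutation of the factors of $U^{\otimes k}$.
Decompose $U^{\otimes k}=\bigoplus_\lambda U_\lambda\otimes E_\lambda$ with
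irreducible representations $U_\lambda$ and multiplicity spaces $E_\lambda$. Then
\[
|\tr(t^k\,|\,U)|=\Bigl|\sum_\lambda\tr(t\,|\,U_\lambda)\tr(\sigma\,|\,E_\lambda)\Bigr|
\leq\sum_\lambda\tr(t\,|\,U_\lambda)\dim E_\lambda=\tr(t\,|\,U)^k .
\]
So the spectral radius of $t$ on $U$ is at most $\tr(t\,|\,U)$. Writing $s(U)$ for
the sum of the absolute values of the eigenvalues, we get
$s(U)\leq\dim U\cdot\tr(t\,|\,U)$ for all~$U$. We apply this to the constituents
$U_\lambda$ of $U^{\otimes k}$. By Weyl's formula their dimensions are bounded by a
polynomial $p(k)$, so $s(U)^k\leq p(k)\tr(t\,|\,U)^k$. Letting $k\to\infty$ gives
$s(U)\leq\tr(t\,|\,U)$, which is the claim.
\end{proof}

Next we state the automorphic input. Let $G_1$ be an inner form of a quasi-split
symplectic, special orthogonal or unitary group over a number field~$F$. Let $E$ be
the quadratic extension that defines $G_1$ in the unitary case, and $E=F$
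otherwise. Let $N$ be the dimension of the standard representation of the dual
group. Let $\rho_1,\dots,\rho_N$ be the eigenvalues in this representation of the
half sum $\rho$ of the positive roots of~$G_1$.

\begin{Thm}[Weak transfer, \cite{Shin,HD}]\label{thm:transfer}
Let $\pi$ be an automorphic representation of $G_1(\Ade_F)$ with the
infinitesimal character of the trivial representation. There are cuspidal
representations $\tau_i$ of $\GL_{N_i}(\Ade_E)$, not necessarily unitary, with
$\sum N_i=N$ and the following properties.
\begin{enumerate}
\item[i)] For almost all places $v$ at which $G_1$ is split and all $w\mid v$, the
Satake parameters of the $\tau_{i,w}$ together are the eigenvalues of the Satake
parameter of $\pi_v$ in the standard representation. (In the unitary case we
identify $G_1(F_v)$ with $\GL_N(E_w)$.)
\item[ii)] At each embedding of $E$ into $\CC$ the infinitesimal characters of the
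$\tau_i$ together form the multiset $\{\rho_1,\dots,\rho_N\}$.
\end{enumerate}
\end{Thm}

For $\pi$ in the discrete spectrum, and with any infinitesimal character, such a
transfer is the main result of \cite[Sections~1.1 and~2.5]{Shin}. Its one
hypothesis, the weighted fundamental lemma for non-split groups together with the
non-standard variant, is supplied by \cite{HD}. A general $\pi$ is a subquotient
of a representation induced from a cuspidal representation of a Levi subgroup
\cite{Lan}. That subgroup is a product of a smaller group of the same kind and of
inner forms of general linear groups over~$E$. One applies Shin's theorem to the
first factor, and the Jacquet--Langlands correspondence \cite{BR} to the
representations of the other factors and their (conjugate) duals. Then one passes
to the cuspidal support. All these steps respect Satake parameters and
infinitesimal characters.

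\begin{Prop}\label{prop:sign}
Suppose that $L$ is classical. Let $\chi:\cP\to\CC$ be the system of eigenvalues of
a common eigenvector in $H^*(Y,\CC)$. If $\chi(T)\in\RR_{\geq0}$ for all $T\in\cP$,
then $\chi$ is identically $1$ on $\cP_v$ for almost all $v\in\Sigma$.
\end{Prop}

\begin{proof}
The restriction $H^*(Y_K,\CC)\to H^*(Y,\CC)$ is surjective and commutes with~$\cP$.
So $\chi$ extends to a character of the full spherical Hecke algebra that occurs
in $H^*(Y_K,\CC)$. By Franke's theorem \cite[Theorem~18]{Fr} this cohomology is
computed, Hecke equivariantly, by automorphic forms. Hence the character belongs to
an automorphic eigenform $\varphi$ on $L(\Ade)$ with the infinitesimal character of
the trivial representation. Let $t_v$ be its Satake parameter at $v\in\Sigma$, and
let $\bar t_v$ be the image of $t_v$ in the adjoint quotient of the dual group.

The Satake isomorphism identifies the span of $\cP_v$ with the complexified
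representation ring of this adjoint quotient. By the formula of Lusztig and Kato,
the character of an irreducible representation corresponds to a linear combination
of double cosets with non-negative coefficients \cite[Sections~3 and~4]{Gr}.
Therefore $\bar t_v$ satisfies the hypothesis of Lemma~\ref{le:positive}, and it is
the exponential of a real cocharacter. We must show that it is conjugate to
$q_v^{\rho}$, the parameter of the trivial representation, for almost all~$v$.

Write each $L_j$ as the adjoint group of a group $G_1$ as in the definition of a
classical group. Some translate of $\varphi$ by $L(\Ade_f)$ has non-zero pull-back
to the product of these groups. Fix $j$ and put $F=F_j$. We obtain an automorphic
representation $\pi$ of $G_1(\Ade_F)$ with the infinitesimal character of the
trivial representation, whose Satake parameters are the images of the $t_v$ for
almost all $v\in\Sigma$. Such a parameter is the product of a central element and
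the exponential of a real cocharacter. The center acts by scalars in the standard
representation, so {\em all $N$ eigenvalues have the same argument}.

Take the representations of Theorem~\ref{thm:transfer} and write
$\tau_i=\eta_i\otimes|\det|^{s_i}$ with $\eta_i$ unitary and $s_i$ real. Let $E'$ be
the smallest extension of $E$ over which $G_1$ is an inner form of a split group.
It has degree at most two. Let $\Sigma_E$ be the set of places of $E$ above
$\Sigma$, with the finitely many exceptions removed. Up to a set of density zero it
consists of the places that split completely in~$E'$, so its Dirichlet density is
at least $1/2$. For $w\in\Sigma_E$ the $N_i$ Satake parameters of $\eta_{i,w}$ have
the same argument, and their product has absolute value one. By the inequality of
arithmetic and geometric means, their sum $a_i(w)$ satisfies $|a_i(w)|\geq N_i$.

The partial Rankin--Selberg function $L^S(s,\eta_i\times\eta_i^\vee)$ converges for
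$s>1$ and has a simple pole at $s=1$ \cite{JS}. Its logarithm is a Dirichlet series
with non-negative coefficients. As $s\to1^+$ we get
\[
N_i^2\sum_{w\in\Sigma_E}q_w^{-s}\leq\sum_{w\in\Sigma_E}|a_i(w)|^2q_w^{-s}
\leq\log\frac1{s-1}+O(1).
\]
Hence $N_i^2\leq2$, and all the $\eta_i$ are Hecke characters.

They agree at the places in $\Sigma_E$. So the composite of $\eta_i/\eta_1$ with the
norm from $E'$ is trivial at almost all places of $E'$ of degree one. Its
$L$-function has a pole at $s=1$, and therefore it is the trivial character. Thus
$\eta_i/\eta_1$ has order at most two, and all the $\eta_i$ have the same
infinitesimal character. By Theorem~\ref{thm:transfer}~ii) the multiset $\{s_i\}$
is a translate of $\{\rho_i\}=\{-\rho_i\}$. By part~i) the eigenvalues of the Satake
parameter of $\pi_v$ are then the numbers $q_v^{\rho_i}$, up to a common factor.
This determines the real cocharacter $\log\bar t_v$ up to the Weyl group and, in
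type $D$, up to a diagram automorphism. The latter fixes~$\rho$, so $\bar t_v$ is
conjugate to $q_v^\rho$.
\end{proof}

\paragraph{\bf Averaging a cycle}
Let $H\subset L$ be a semisimple $\QQ$-subgroup whose Lie algebra is stable under
the Cartan involution at~$x$. Let $\xi$ be a unit $r$-vector that spans the tangent
space of $H^+x$ at~$x$. For $\gamma\in L(\QQ)^+$ let $\mu_\gamma$ be the
$H^+$-invariant probability measure on the closed orbit
$\Lambda\bs\Lambda\gamma H^+$. Consider the functionals
\[
z_\gamma(\alpha)=\int\alpha_\xi\,d\mu_\gamma,\qquad c(\alpha)=\int_\Omega\alpha_\xi
\]
on $r$-forms with compact support on~$Y$. As in \eqref{eq:class}, the first is a
normalized integral over a properly immersed oriented manifold, uniformized by
$\gamma H^+x$. So it defines an element of $H^r_c(Y,\RR)^\vee$.

\begin{Thm}\label{thm:average}
Suppose that $L$ is classical. Then $c$ defines an element of
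$H^r_c(Y,\RR)^\vee$, and this element is a finite convex combination of the
$z_\gamma$ in which $z_1$ has positive weight.
\end{Thm}

\begin{proof}
Let $\cP$ act on functionals by transposition. By \eqref{eq:hecke} the measure
$f\mapsto\int Tf\,d\mu_1$ is an $H^+$-invariant probability measure supported on
finitely many orbits $\Lambda\bs\Lambda\gamma H^+$. So $Tz_1$ is a finite convex
combination of the $z_\gamma$ for every $T\in\cP$. We also have $Tc=c$. For any $A$
as in Lemma~\ref{le:mixing}, dominated convergence gives
$A^kz_1(\alpha)\to c(\alpha)$. In particular $c$ vanishes on differentials of
compactly supported forms.

Let $W\subset H^r_c(Y,\CC)^\vee$ be the span of the elements $T(z_1-c)$ with
$T\in\cP$. Since $\cP$ is commutative, $A^k$ tends to zero on $W$ for every such
$A$. For the same reason $W$ has a complete flag that is stable under $\cP$. Let
$\chi_1,\dots,\chi_m$ be the systems of eigenvalues on its graded pieces. Then
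$|\chi_i(A)|<1$. By Poincar\'e duality the system $T\mapsto\chi_i(\check T)$ occurs
in $H^*(Y,\CC)$. If $\chi_i$ took only non-negative values, then
Proposition~\ref{prop:sign} would allow us to choose the places $v_j$ so that
$\chi_i(A)=1$. Hence $\chi_i$ takes a value outside $\RR_{\geq0}$.

After passing to a power we find $S_i\in\cP$ such that $u_i=\chi_i(S_i)$ is non-zero
and $\operatorname{Re}u_i\leq0$. Then
\[
R_i=\frac{S_i^2-2\operatorname{Re}(u_i)\,S_i+|u_i|^2\cdot1}
{1-2\operatorname{Re}(u_i)+|u_i|^2}
\]
is a convex combination of elements of $\cP$ in which $1$ has positive weight, and
$\chi_i(R_i)=0$. The product $R=R_1\cdots R_m$ annihilates $W$, so $Rz_1=c$. It has
the form $\varepsilon\cdot1+(1-\varepsilon)R'$ with $0<\varepsilon\leq1$ and
$R'\in\cP$. Thus $c=\varepsilon z_1+(1-\varepsilon)R'z_1$.
\end{proof}

\section{Cones of special subvarieties}
\label{sec:cones}

We return to the Shimura variety $X=\Gamma\bs\cD$, which is {\em of abelian type
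throughout this section}. For a semisimple $\QQ$-subgroup $L\subset G$ and a
multivector $\xi$ on $\cD$ we put $c(L,\xi)(\alpha)=\int\alpha_\xi\,d\mu_L$.
Theorem~\ref{thm:average} takes the following form on~$X$.

\begin{Prop}\label{prop:interior}
Let $(H,x)$ be a geodesic pair with unit multivector $\xi$. Let $L\subset G$ be a
classical $\QQ$-subgroup of non-compact type with $H\subset L$ and $x\in\cD(L)$.
Then $c(L,\xi)$ defines a cohomology class on $X$. This class is a finite convex
combination of normalized classes of geodesic pairs of the same type as $(H,x)$, in
which $z(H,x)$ has positive weight.
\end{Prop}

\begin{proof}
Apply Theorem~\ref{thm:average} to $L^{\ad}$, its symmetric space $\cD_L=L^+x$ and
the image of~$H$. The group $\Lambda$ is commensurable with the image of
$\Gamma\cap L^+$ in $L^{\ad}$. Let $\Lambda'$ be their intersection. We have a finite
covering $p:\Lambda'\bs\cD_L\to Y$ and a proper map $q:\Lambda'\bs\cD_L\to X$.

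The operator $(\deg p)^{-1}q_*p^*$ on currents sends $c$ to $c(L,\xi)$. It sends
$z_\gamma$ to a convex combination of the normalized integrals over the images of
the submanifolds $\delta H^+x$ with $\delta\in\Lambda\gamma$, and each of these has
positive weight. An element $\delta\in L^{\ad}(\QQ)^+$ acts on $L$ by an
automorphism defined over $\QQ$, and it lifts to $L^+\subset G^+$. Hence
$(\delta H\delta^{-1},\delta x)$ is a geodesic pair of the same type as $(H,x)$. For
$\gamma=\delta=1$ it is the pair $(H,x)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:introav}]
Take $L=G$, which is classical by Lemma~\ref{le:classical}. The current $c(G,\xi)$
is obtained by integrating against a $G^+$-invariant multivector field, so its class
is that of an invariant form. By Lemma~\ref{le:family}~ii) the subvarieties in the
convex combination can be taken to be special.
\end{proof}

\paragraph{\bf Limits of normalized classes}
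We use two results from homogeneous dynamics, in the form given in
\cite[Sections~2 and~4.2]{CU}.
\begin{enumerate}
\item[(DM)] (Dani--Margulis \cite{DM}) There is a compact set
$C\subset\Gamma\bs G^+$ with the following property. If $U$ is a unipotent
one-parameter subgroup and the orbit $\Gamma\bs\Gamma gU$ misses $C$, then
$gUg^{-1}$ lies in a proper parabolic $\QQ$-subgroup of $G$.
\item[(MS)] (Mozes--Shah \cite{MS}) Let $M_i\subset G$ be semisimple
$\QQ$-subgroups of non-compact type. Along a subsequence, the measures $\mu_{M_i}$
converge weakly to the invariant probability measure $\mu_L$ on a closed orbit
$\Gamma\bs\Gamma L^+$, where $L$ is a connected $\QQ$-subgroup that contains all
these~$M_i$. The radical of $L$ is unipotent, and if $L$ is semisimple, then it is of
non-compact type.
\end{enumerate}

\begin{Prop}\label{prop:limit}
Every sequence of normalized classes of dimension $d\geq1$ has a subsequence that
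can be written as $z(H_i,x_i)$, without changing the types, in such a way that the
following holds. There is a classical $\QQ$-subgroup $L\subset G$ of non-compact
type with $H_i\subset L$ and $x_i\in\cD(L)$ for all~$i$. If $\xi_i$ is the unit
multivector of $(H_i,x_i)$, then $c=c(L,\xi_i)$ does not depend on $i$, and
$z(H_i,x_i)\to c$.
\end{Prop}

We do not claim that $\cD(L)$ is a complex submanifold of $\cD$. This is why
Section~\ref{sec:hecke} deals with general locally symmetric spaces.

\begin{proof}
We first move the base points into a compact set. Fix $x_0\in\cD$. Let $(H,x)$ be a
geodesic pair, let $M$ be as in Lemma~\ref{le:family}, and write $x=gx_0$. We claim,
following \cite[Section~4.2]{CU}, that $\Gamma\bs\Gamma M^+g$ meets~$C$. Choose a
unipotent one-parameter subgroup $U\subset M^+$ with non-trivial projection to each
non-compact simple factor. If the claim fails, then by (DM) each $mUm^{-1}$ with
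$m\in M^+$ lies in a proper parabolic $\QQ$-subgroup. There are countably many of
those. So one of them, say $P$, works for a set of $m$ of positive measure, and
hence for all $m$. Then $P$ contains the non-compact factors of $M^+$. As $M$ is of
non-compact type, $P$ contains $M$, contrary to Lemma~\ref{le:family}~i). This
proves the claim.

For $\gamma\in\Gamma$ and $m\in M^+$ the pair $(\gamma H\gamma^{-1},\gamma mx)$ has
the same type and normalized class as $(H,x)$, by Lemma~\ref{le:family}~ii). So we
can represent our sequence by pairs $(H_i,x_i)$ with all $x_i$ in a compact subset
of~$\cD$. Let $M_i$ be the associated groups. Pass to a subsequence and take $L$ as
in (MS).

If the unipotent radical of $L$ were non-trivial, then by the theorem of Borel and
Tits $L$, and with it $M_i$, would lie in a proper parabolic $\QQ$-subgroup. So $L$
is semisimple and of non-compact type. By Mostow's theorem $\cD(L)$ meets
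$\cD(M_i)=M_i^+x_i$, and therefore $x_i\in\cD(L)$. The group
$Z_G(L)^+\subset Z_G(M_i)^+$ fixes $x_i$, so $\cD(L)=L^+x_i$ for every $i$ by
Lemma~\ref{le:cartan}.

To each $\QQ$-simple factor of $L$ some $M_i$ has non-trivial projection. Otherwise
$\mu_L$ would be supported on the closed orbit of the product of the other factors.
Since $M_i$ is of non-compact type, the subspace $\fm_i\cap\fp_{x_i}$ then has
non-zero projection to this factor. It is a complex subspace, because $J_{x_i}$
normalizes $\fm_i$. By Lemma~\ref{le:classical} the group $L$ is classical.

Let $\fs_i\subset\fl$ be the sum of the non-compact simple ideals of $\fh_i$, so that
$\fh_i\cap\fp_{x_i}=\fs_i\cap\fp_{x_i}$. A real semisimple Lie algebra has only
finitely many conjugacy classes of semisimple subalgebras (\cite{Ri}, see also
\cite[Appendix~A]{EMV}). Passing to a subsequence and renumbering, we may assume that
$\fs_i=\Ad(\ell_i)\fs_1$ with $\ell_i\in L^+$. Write $\ell_i^{-1}x_i=\exp(Y_i)x_1$
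with $Y_i\in\fl\cap\fp_{x_1}$. By Lemma~\ref{le:cartan} the element $Y_i$
normalizes~$\fs_1$. After replacing $\ell_i$ by $\ell_i\exp(Y_i)$ we have in addition
$\ell_ix_1=x_i$. Since $\ell_i$ is a holomorphic isometry of $\cD$, it follows that
$\xi_i=\ell_i\xi_1$. As $\mu_L$ is invariant under $L^+$, the functional
$c=c(L,\xi_i)$ does not depend on~$i$.

The $\ell_i$ are bounded because the $x_i$ are, so we may assume that
$\ell_i\to\ell\in L^+$. Let $\alpha$ be a closed form with compact support. The
functions $g\mapsto\alpha_{\xi_1}(g\ell_i)$ converge uniformly, and
Lemma~\ref{le:family}~iii) gives
\[
z(H_i,x_i)(\alpha)=\int\alpha_{\xi_1}(g\ell_i)\,d\mu_{M_i}(g)
\longrightarrow\int\alpha_{\xi_1}(g\ell)\,d\mu_L(g)=c(\alpha).\qedhere
\]
\end{proof}

\paragraph{\bf The main result}
The following statement contains Theorem~\ref{thm:intro}.

\begin{Thm}\label{thm:main}
Let $X=\Gamma\bs\cD$ be of abelian type, with $\Gamma$ any arithmetic group, and let
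$\cT$ be any set of types of dimension~$d$. The special subvarieties with type in
$\cT$ and the weakly special subvarieties with type in $\cT$ generate the same cone
$\cC\subset H^{2n-2d}(X,\RR)$. It is generated by finitely many of the special ones,
and in particular it is rational polyhedral. The classes in either family generate a
finitely generated semigroup.
\end{Thm}

\begin{proof}
All points have the same class, so let $d\geq1$. For the statements on cones we may
assume that $\Gamma$ is neat. Let $\cS$ be the set of normalized classes of geodesic
pairs with type in~$\cT$. By Lemma~\ref{le:family}~ii) it is countable, and each of
its elements is a positive multiple of the class of a special subvariety with type
in~$\cT$. Given a sequence in $\cS$, Proposition~\ref{prop:limit} provides a
subsequence that satisfies condition~i) of Lemma~\ref{le:crit}. It satisfies
condition~ii) by Proposition~\ref{prop:interior}, applied to $(H_i,x_i)$ and~$L$.
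Hence $\conv(\cS)$ is the convex hull of finitely many elements of $\cS$, and these
generate~$\cC$.

Now let $\Gamma$ be arbitrary. Let $S$ be the semigroup with zero generated by one of
the two families. Let $S_0\subset S$ be generated by finitely many classes that
generate~$\cC$. Let $S_1\supset S$ be the set of points of $\cC$ in the lattice given
by integral Borel--Moore homology. By Gordan's argument $S_1$ is a finite union of
translates of~$S_0$. So $\QQ[S_1]$ is a finite module over the noetherian ring
$\QQ[S_0]$, and the same holds for its submodule $\QQ[S]$. Hence $S$ is a finite union
of translates of~$S_0$.
\end{proof}

\section{The cases of Heegner divisors and Hecke correspondences}
\label{sec:cases}

Consider an even lattice of signature $(n,2)$ with $n\geq2$, and a subgroup $\Gamma$
of finite index in its orthogonal group that preserves the domain~$\cD$. A finite
cover of $X=\Gamma\bs\cD$ is a Shimura variety of abelian type, by the Kuga--Satake
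construction. The subdomains $v^\perp$, for real vectors $v$ of positive norm, form
one type. If a geodesic pair $(H,x)$ has this type, then $H_\RR$ is the image of
$\SO(v^\perp)$, because that group has finite centralizer. Its fixed line $\RR v$ is
therefore rational. So the weakly special subvarieties of this type are exactly the
irreducible components of Heegner divisors.

\begin{Cor}
The irreducible components of the Heegner divisors generate a rational polyhedral
cone in $H^2(X,\RR)$. If $n\geq3$, or if $X$ is a Hilbert modular surface, the same
holds in $\mathrm{Pic}(X)\otimes\RR$.
\end{Cor}

\begin{proof}
We may assume that $\Gamma$ is neat. The first claim is then a case of
Theorem~\ref{thm:main}. In the situation of the second, $\Gamma$ is an irreducible
lattice in a group of real rank two, so $H^1(X,\QQ)=0$. A smooth projective
compactification $\overline X$ then also has vanishing first Betti number, and
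$\mathrm{Pic}(\overline X)\otimes\QQ$ injects into $H^2(\overline X,\QQ)$. The kernel
of the restriction to $H^2(X,\QQ)$ is spanned by the boundary divisors. Hence
$\mathrm{Pic}(X)\otimes\QQ$ injects into $H^2(X,\QQ)$.
\end{proof}

This contains the main theorem of \cite{BM}. It also covers the irreducible
components of Hirzebruch--Zagier cycles, a case suggested at the end of that paper.

For a second example let $X=\Gamma\bs\cD$ be compact, with $\Gamma$ neat. In
$X\times X$ the subdomains of the same type as the diagonal are the graphs of the
elements $g\in G^+$. Such a graph has algebraic image if and only if $g$
commensurates the image of $\Gamma$ in $\mathrm{Aut}(\cD)$. The image is then the
Hecke correspondence~$T_g$. Theorem~\ref{thm:main} for $X\times X$ gives the
following.

\begin{Cor}\label{cor:hecke}
Let $X$ be compact and of abelian type. There are finitely many Hecke
correspondences $T_{g_1},\dots,T_{g_s}$ such that every Hecke correspondence acts on
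$H^*(X,\QQ)$ as a linear combination of the $T_{g_i}$ with non-negative integer
coefficients.
\end{Cor}

We expect Theorem~\ref{thm:main} to hold for all Shimura varieties. Our proof would
give this if Proposition~\ref{prop:sign} were known for groups of type $E_6$ and
$E_7$ and for the triality forms of~$D_4$. We are not able to prove it in those
cases.

\end{document}
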